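# Polynomial Inapproximability of Disjoint Paths: From Label Cover and Densest Subgraph to Grids

Claude

*Autonomous unpublished manuscript*

## Abstract

Node-Disjoint Paths and Edge-Disjoint Paths have $O(\sqrt N)$-approximation algorithms in undirected $N$-vertex graphs. The strongest published lower bound, due to Chuzhoy, Kim and Nimavat, is $N^{\Omega(1/(\log\log N)^2)}$. Whether a fixed power of $N$ is necessary has remained open.

We show that it is necessary under either of two standard conjectures. If the two-query Sliding Scale Conjecture holds, then for some constant $\gamma>0$ neither problem has a polynomial-time $N^\gamma$-approximation unless $\mathsf P=\mathsf{NP}$. If the Dense versus Random Conjecture holds, then neither has a polynomial-time $N^{1/41-\varepsilon}$-approximation. The results hold for node-disjoint paths in grids, and for both problems in walls, which are planar and have maximum degree three.

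Both results follow from unconditional polynomial-time reductions, one from satisfiable 2-CSP and one from Densest $k$-Subgraph. The main tool is a polynomial-size way of gluing together many copies of an instance. It turns one unknown solution into many disjoint solutions, while leaving little to be gained by mixing copies.

## 1 Introduction

In *Node-Disjoint Paths* (NDP), we are given an undirected graph and a list of demand pairs of vertices. The goal is to connect as many pairs as possible by paths that share no vertex. In *Edge-Disjoint Paths* (EDP), the paths may share vertices but not edges. Both problems are solvable in polynomial time for a fixed number of pairs [RS95]. In general, both have $O(\sqrt N)$-approximations [KS04, CKS06].

Polynomial ratios persist even in very simple graphs. For NDP in grids and EDP in walls, the best published ratio is $\tilde O(N^{1/4})$ [CK15]. Polynomial hardness has long been known in directed graphs [GKRSY03]. In undirected graphs, a sequence of results culminating in [CKN18] has come close to it, but the exponent in these results tends to zero. This leaves the following question.

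> Can undirected disjoint paths be approximated within $N^\gamma$ in polynomial time for every constant $\gamma>0$?

**Our Results and Techniques.** We show that a positive answer would give equally good algorithms for two central problems in hardness of approximation. By a *routing problem* we mean NDP in grids, NDP in walls, or EDP in walls.

**Theorem 1.1.** *For every $\varepsilon\in(0,1)$ there is $\gamma=\Omega(\varepsilon^4)$ with the following property. Suppose that some routing problem has a polynomial-time $N^\gamma$-approximation. Then, given a satisfiable 2-CSP instance of size $n$, one can satisfy an $n^{-\varepsilon}$ fraction of its constraints in polynomial time. The reduction is deterministic.*

**Theorem 1.2.** *Let $\alpha$ be nondecreasing. If some routing problem has a polynomial-time $\alpha(N)$-approximation, then Densest $k$-Subgraph has a randomized polynomial-time $O(\alpha(n^{18})^2\log^6 n)$-approximation.*

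The two conjectures in the next theorem are stated in Section 2.2.

**Theorem 1.3.** *The following hold for each routing problem.*

1. *Assume the two-query Sliding Scale Conjecture and $\mathsf P\ne\mathsf{NP}$. Then for some constant $\gamma>0$ there is no polynomial-time $N^\gamma$-approximation.*
2. *Assume the Dense versus Random Conjecture. Then for every $\varepsilon>0$ there is no randomized polynomial-time $N^{1/41-\varepsilon}$-approximation.*

Theorem 1.3 is conditional. We do not prove polynomial hardness from $\mathsf P\neq\mathsf{NP}$ alone, or from the assumptions of [CKN18].

We now outline the proofs. Separator theorems break a routing in a grid into many small, independent groups of paths. A grid is therefore suited to expressing the task of finding *many disjoint* solutions to a problem. A satisfiable CSP, however, may have just one solution.

To bridge this difference, we take $r$ copies of the instance. For each variable we create $r$ *sites*, and each label of that variable matches the copies to these sites by its own permutation. Whichever assignment is the satisfying one, its $r$ copies occupy every site exactly once. The reduction does not need to know the assignment.

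The danger is that a group of paths may combine fragments of many copies. We prevent this by choosing the permutations so that the incidence structure between copies and sites is locally sparse. Groups have polynomial size, and we can afford to lose a small power of $n$. Hence a large constant girth is enough, and $r$ can be polynomial.

A group that stays within one copy can still use many labels for each variable. In that case we find a much smaller sub-instance that retains a noticeable share of its constraints, and we recurse on it. The recursion has constant depth.

**Previous Works.** Our proof builds on that of Chuzhoy, Kim and Nimavat [CKN18]. Three ideas come from their work:

- representing vertices by blocks of terminals, and routing each solution as a bundle that snakes through its blocks;
- analyzing a routing by separators;
- feeding the output of an approximation algorithm back into the reduction.

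Our edge colors play the role of their "bundles". We give a self-contained, deterministic version of these steps.

The reduction in [CKN18] starts from the parallel repetition of a 3-coloring game. It uses a special property of that game: a satisfiable instance has a family of solutions that covers all labels evenly. Arbitrary Label Cover instances need not have this property.

Chuzhoy, Dalirrooyfard, Grinberg and Tan [CDGT23] reduced Densest $k$-Subgraph to the graph partitioning problem behind [CKN18]. Building on [KLS00], they inflate a graph so that one dense subgraph gives rise to many. Their construction has size $n^{O(\log n)}$, so it does not transfer polynomial hardness. Our gluing construction serves the same purpose at polynomial size. Its explicit version uses Margulis's method for constructing graphs of large girth [Mar82].

| Inapproximability factor | Assumption | Reference |
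|---|---|---|
| $\log^{1/2-\varepsilon}N$ | $\mathsf{NP}\not\subseteq\mathsf{ZPTIME}(n^{\mathrm{polylog}\,n})$ | [ACGKTZ10] |
| $2^{\Omega(\sqrt{\log N})}$ | $\mathsf{NP}\not\subseteq\mathsf{DTIME}(n^{O(\log n)})$ | [CKN17] |
| $2^{\log^{1-\varepsilon}N}$ | $\mathsf{NP}\not\subseteq\mathsf{RTIME}(n^{\mathrm{polylog}\,n})$ | [CKN18] |
| $N^{\Omega(1/(\log\log N)^2)}$ | $\mathsf{NP}\not\subseteq\mathsf{RTIME}(2^{n^\delta})$ for some $\delta>0$ | [CKN18] |
| $N^{\Omega(1)}$ | Two-query Sliding Scale and $\mathsf P\ne\mathsf{NP}$ | This paper |
| $N^{1/41-\varepsilon}$ | Dense versus Random | This paper |

*Table 1: Hardness of NDP and EDP in undirected graphs.*

**Other Related Works.** Strict disjointness is essential to our results. If each edge may be used twice, EDP has a polylogarithmic approximation [CL12]. For Densest $k$-Subgraph, an $O(n^{1/4+\varepsilon})$-approximation is known [BCCFV10], and the Dense versus Random Conjecture is supported by Sum-of-Squares lower bounds [JPRX23].

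**Organization.** Section 2 contains definitions and the results we quote. Section 3 constructs the gluing, which we call an overlay. Section 4 turns an overlay into a routing instance. Section 5 proves Theorems 1.1–1.3.

## 2 Preliminaries

Logarithms are in base two. We write $[r]=\{1,\dots,r\}$ and $a_+=\max\{a,0\}$. The number of edges of a graph $P$ is $e(P)$. Instances of bounded size can be solved by brute force, so we assume throughout that $n$ is sufficiently large.

### 2.1 List of Problems

**Routing in Grids and Walls.** The $a\times b$ grid has vertex set $[a]\times[b]$, where $(i,j)$ lies in row $i$ and column $j$. Its *wall* keeps all horizontal edges, and keeps the vertical edge between $(i,j)$ and $(i+1,j)$ exactly when $i+j$ is even. Corners of degree one are then deleted. As in [CKN18], different demand pairs may share a terminal.

It is convenient to treat the three routing problems together. An *$\alpha$-router* is a polynomial-time algorithm that receives a wall and demand pairs in it, where the underlying grid has $N$ vertices. It returns node-disjoint paths **in the grid** that route at least $\mathrm{OPT}/\alpha(N)$ pairs, where $\mathrm{OPT}$ is the NDP optimum **in the wall**.

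**Proposition 2.1.** *For nondecreasing $\alpha$, a polynomial-time $\alpha$-approximation for any routing problem yields a $9\alpha$-router.*

The proof is in Appendix A.

**2-CSP.** An instance consists of variables $X$, an alphabet $\Sigma$, and $m$ constraints. Each constraint specifies two distinct variables and the pairs of labels allowed on them. The size of the instance is $n=|X||\Sigma|+m$. Label Cover is a special case.

**Densest $k$-Subgraph.** Given an $n$-vertex graph and an integer $2\le k\le n$, find $k$ vertices that span as many edges as possible.

### 2.2 Hypotheses

The first hypothesis is the two-query, polynomial-error case of a conjecture of Bellare, Goldwasser, Lund and Russell [BGLR93]. It is implied by Moshkovitz's Projection Games Conjecture [Mos15]. We need neither the projection property nor near-linear size.

**Conjecture 2.2 (Two-query Sliding Scale).** *For some $\varepsilon>0$, it is NP-hard to distinguish satisfiable 2-CSP instances of size $n$ from those in which every assignment satisfies less than an $n^{-\varepsilon}$ fraction of the constraints.*

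The second hypothesis comes from [BCCFV10, CDK12]; see [CDM17] for the general statement. We use only the following special case.

**Conjecture 2.3 (Dense versus Random).** *Let $k=\lfloor n^{1/3}\rfloor$. For every sufficiently small $\delta>0$, no randomized polynomial-time algorithm does both of the following with probability $1-o(1)$:*

- *accept any given $n$-vertex graph that has a $k$-vertex subgraph of average degree at least $k^{1/2-\delta}$;*
- *reject the random graph $G(n,n^{-1/2})$.*

### 2.3 Separators

A *string graph* is an intersection graph of curves in the plane. In particular, the intersection graph of a family of connected subgraphs of a grid is a string graph. A *$b$-separator* of a $\nu$-vertex graph is a set of vertices whose removal leaves components with at most $b\nu$ vertices each.

**Theorem 2.4 ([Mat14]).** *Every string graph with $m\ge2$ edges has a $2/3$-separator of size $O(\sqrt m\log m)$.*

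**Theorem 2.5 ([LR99]; see also [BGHK95]).** *If a $\nu$-vertex graph has a $2/3$-separator of size $t$, then a $3/4$-separator of size $O(t\log\nu)$ can be found in deterministic polynomial time.*

Sharper bounds are known [DRSW26], but they would only affect logarithmic factors below.

## 3 Many Solutions from One via Sparse Overlays

Let $H$ be a graph whose vertices are divided into $k$ *classes* by a map $c:V(H)\to[k]$. Classes may be empty.

**Definition 3.1 (Overlay).** An *overlay* of $H$ with $r$ *copies* consists of a permutation $\pi_u$ of $[r]$ for each $u\in V(H)$. Its *sites* are the elements of $[k]\times[r]$. Copy $x\in[r]$ places vertex $u$ at the site
$$\phi(x,u)=(c(u),\pi_u(x)).$$
For a set $T$ of sites, let $d_T(x)=|\{u:\phi(x,u)\in T\}|$. The overlay is *$(t,\Delta)$-sparse* if every set $T$ of at most $t$ sites satisfies
$$\sum_{x\in[r]}(d_T(x)-1)_+\le\Delta|T|.$$

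Suppose that $U\subseteq V(H)$ contains at most one vertex from each class. Then $\phi$ is injective on $[r]\times U$, so the $r$ copies of $U$ are disjoint. This will give completeness. Sparsity will give soundness: once we discard one vertex from each copy, a small set of sites is used only $\Delta$ times per site on average.

We give two constructions. The first is deterministic, and the second has better parameters.

**Lemma 3.2.** *Suppose that $|V(H)|\le n$, and let $D\ge1$ be an integer. In time $n^{O(D)}$ one can construct an overlay with $r=n^{O(D)}$ copies that is $(t,t^{1/D}+1)$-sparse for every $t$.*

*Proof.* The matrices $A=\begin{pmatrix}1&2\\0&1\end{pmatrix}$ and $B=\begin{pmatrix}1&0\\2&1\end{pmatrix}$ freely generate a free group [San47]. Hence so do the conjugates
$$M_u=B^uAB^{-u}=\begin{pmatrix}1-4u&2\\-8u^2&1+4u\end{pmatrix},\qquad u\in[n].$$
Every row of $M_u^{\pm1}$ has absolute sum at most $13n^2$. Choose a prime $q=n^{O(D)}$ with $q>(13n^2)^{4D}+1$. A nonempty reduced word of length at most $4D$ in these matrices differs from the identity over $\mathbb Z$, and its entries have absolute value less than $q-1$. It therefore differs from the identity modulo $q$.

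Identify $V(H)$ with a subset of $[n]$, and identify $[r]$ with $\mathrm{SL}_2(\mathbb F_q)$. Set $\pi_u(x)=xM_u$. Note that each copy places distinct vertices at distinct sites.

Fix a set $T$ of sites. For each copy $x$, join its $d_T(x)$ sites in $T$ by a path, and label the edges of this path by $x$. We obtain a multigraph on $T$ with $\sum_x(d_T(x)-1)_+$ edges. We claim that it has no cycle of length at most $2D$, counting parallel edges as a cycle.

Suppose that there is such a cycle. Its edges cannot all have the same label. Split it into maximal runs of equal labels $x_0,\dots,x_{\ell-1}$, and put $x_\ell=x_0$. Here $2\le\ell\le2D$. Let $z_i$ be the site where the run of $x_{i-1}$ meets the run of $x_i$, and write
$$z_i=\phi(x_{i-1},u_i)=\phi(x_i,u_i').$$
We have $u_i\ne u_i'$ because $x_{i-1}\ne x_i$. We have $u_i'\ne u_{i+1}$ because $z_i\ne z_{i+1}$. Thus
$$M_{u_1}M_{u_1'}^{-1}\cdots M_{u_\ell}M_{u_\ell'}^{-1}$$
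is a reduced word of length at most $4D$. Since $x_i=x_{i-1}M_{u_i}M_{u_i'}^{-1}$ and $x_\ell=x_0$, this word is the identity modulo $q$, a contradiction.

Finally, a graph on $T$ of girth greater than $2D$ has at most $(|T|^{1/D}+1)|T|$ edges. Otherwise it would have a subgraph of minimum degree greater than $|T|^{1/D}+1$. A breadth-first search to depth $D$ in that subgraph would reach more than $|T|$ vertices. ∎

**Lemma 3.3.** *Let $\sigma,t$ be positive integers, and suppose that every class has at most $\sigma$ vertices. Put $r=44\sigma^2t$ and $\Delta=2\lceil\log(rk)\rceil$. Independent uniformly random permutations form a $(t,\Delta)$-sparse overlay with probability at least $39/40$.*

*Proof.* Fix a set $T$ of $\ell$ sites, where $1\le\ell\le t$, and let $\mu=\Delta\ell/2$. At most $\sigma\ell$ pairs $(u,z)$ have $z\in T$ and $z$ in the class of $u$. Call a statement of the form
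$$\phi(x,u)=z\quad\text{and}\quad\phi(x,u')=z',\qquad u\ne u',\quad z,z'\in T,$$
a *double hit*. There are at most $r(\sigma\ell)^2$ possible double hits.

If $T$ violates sparsity, then $\sum_x\lfloor d_T(x)/2\rfloor\ge\mu$. So $\mu$ double hits occur that involve $2\mu$ distinct pairs $(x,u)$.

A fixed collection of this kind prescribes $2\mu$ values of the permutations. Unless the collection is impossible, it prescribes at most $\ell\le r/2$ values of any one permutation. It therefore occurs with probability at most $(2/r)^{2\mu}$. Using $\mu\ge\ell$, we find that $T$ violates sparsity with probability at most
$$\binom{r\sigma^2\ell^2}{\mu}\Big(\frac2r\Big)^{2\mu}\le\Big(\frac{4e\sigma^2\ell}{r}\Big)^{\mu}\le4^{-\mu}\le(rk)^{-2\ell}.$$
There are at most $(rk)^\ell$ choices of $T$. The total failure probability is at most $\sum_{\ell\ge1}(rk)^{-\ell}\le1/43$. ∎

## 4 Routing Instances from Colored Graphs

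### 4.1 Problems and Results

A *colored graph* is a simple graph $H$ with $k$ vertex classes and $h$ edge colors, in which adjacent vertices belong to different classes. We consider two kinds of subgraphs.

- A *rainbow transversal* has at most one vertex of each class and at most one edge of each color.
- A *proper* subgraph has no two edges of the same color at a common vertex.

Given positive integer weights $w(1),\dots,w(k)$ on the classes, write $w(P)=\sum_{u\in V(P)}w(c(u))$. Throughout the paper,
$$s(h)=\lceil Kh\log^4(2h)\rceil,$$
where $K$ is a sufficiently large absolute constant.

The next theorem is the common step in both reductions.

**Theorem 4.1.** *Given a colored graph $H$ and an overlay with $r$ copies, one can construct in polynomial time a grid with $N\le16r^3kh^2$ vertices, and demand pairs in its wall, with the following properties.*

- *(Completeness) If $H$ has a rainbow transversal with $f$ edges, then $rf$ pairs can be routed by node-disjoint paths in the wall.*
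- *(Soundness) Suppose that the overlay is $(2s(h),\Delta)$-sparse. Let $w$ be positive integer class weights with sum $W$. Given node-disjoint paths in the grid that route $R\ge4\Delta rk$ pairs, one can find in polynomial time a proper subgraph $P$ of $H$, without isolated vertices, such that*
$$1\le e(P)\le s(h)\qquad\text{and}\qquad e(P)\ge\frac{R}{4\Delta rW}\,w(P).$$

### 4.2 Proof of Theorem 4.1

**The construction.** Let $L=2rh$. The grid has $4rh$ rows and $(rk+1)L$ columns. Number the sites $1,\dots,rk$. For a site $z$ and a color $i\in[h]$, define the terminal
$$\tau(z,i)=\big(2((r-1)h+i),\ zL\big).$$
The *block* $B_z$ is the vertical grid path from $\tau(z,1)$ to $\tau(z,h)$. Blocks are pairwise disjoint, and each has $2h-1$ vertices.

For every copy $x$ and every edge $uv$ of $H$, of color $i$, create the demand pair
$$\big(\tau(\phi(x,u),i),\ \tau(\phi(x,v),i)\big).$$
We say that $(x,uv)$ *generates* this pair.

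**Completeness.** We draw $rh$ disjoint paths, called *tracks*, from column $L$ to column $rkL$. They are indexed by $(x,i)\in[r]\times[h]$. At *offset* $o\in\{0,\dots,r-1\}$, track $(x,i)$ runs along row
$$2((x-1+o)h+i).$$
These rows are distinct and even, and they lie strictly between the first and last rows.

We can shift all tracks by two rows simultaneously, using two consecutive columns of the wall. For even $y$ and even $j$, a track in row $y$ can follow
$$(y,j),\ (y+1,j),\ (y+1,j+1),\ (y+2,j+1).$$
For even $y$ and odd $j$, it can follow
$$(y,j),\ (y-1,j),\ (y-1,j+1),\ (y-2,j+1).$$
In each of the two columns a track occupies two consecutive rows. Different tracks are translates of one another by a nonzero even number of rows, so they remain disjoint.

Any change of offset takes at most $(r-1)h$ such shifts. Allowing one extra column for parity, it needs at most $2(r-1)h+1\le L-1$ columns. We may therefore prescribe the offset at each column $zL$ independently.

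Let $F$ be a rainbow transversal with $f$ edges. Each site $z$ equals $\phi(x,u)$ for at most one pair $(x,u)\in[r]\times V(F)$. If there is such a pair, prescribe offset $r-x$ at column $zL$. Then track $(x,i)$ passes through $\tau(z,i)$ for every $i$.

Consequently, for every copy $x$ and every edge $uv$ of $F$, of color $i$, track $(x,i)$ contains both terminals of the pair generated by $(x,uv)$. We route this pair along the track. The edges of $F$ have distinct colors, so each track is used at most once. This routes $rf$ pairs.

**Soundness.** Write $s=s(h)$. Each routed path has its two endpoints in the blocks of two sites, which we call its *end sites*. We first break the routing into small groups.

**Claim 4.2.** *In polynomial time one can discard at most half of the paths and partition the rest into groups of at most $s$ paths, so that paths in different groups have no common end site.*

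*Proof.* Associate with each path the union of the path and the blocks of its two end sites. This is a connected subgraph of the grid. Let $I$ be the intersection graph of these subgraphs. It is a string graph.

The paths are disjoint. So if two of them are adjacent in $I$, then one meets a block at an end site of the other. This includes the case of a common end site, since a path meets its own blocks. Each block meets fewer than $2h$ paths. Hence any $\nu$ vertices of $I$ span at most $4h\nu$ edges.

While some component has $\nu>s$ vertices, apply Theorems 2.4 and 2.5 to it and delete the resulting $3/4$-separator. Since $4h\le\nu$, this separator has $O(\sqrt{h\nu}\log^2\nu)$ vertices. Charge the deletion equally to the vertices of the component. Each is charged $O(\sqrt h\log^2\nu/\sqrt\nu)$.

The components in which a fixed vertex is charged all have size greater than $s$, and each is at most $3/4$ as large as the preceding one. The function $\log^2\nu/\sqrt\nu$ is decreasing in this range. The total charge to a vertex is therefore
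$$O\Big(\sqrt h\sum_{j\ge0}\frac{\log^2((4/3)^js)}{\sqrt{(4/3)^js}}\Big)=O\Big(\frac{\sqrt h\log^2s}{\sqrt s}\Big)=O\Big(\frac{\log^2K}{\sqrt K}\Big).$$
For large $K$ this is at most $1/2$. Take the remaining components as the groups. Paths with a common end site are adjacent in $I$, so they lie in the same group. ∎

Label each remaining path by one pair $(x,uv)$ that generates its demand. Distinct paths receive distinct labels.

Fix a group, and let $T$ be its set of end sites. Then $|T|\le2s$. For each copy $x$, let $H_x$ be the subgraph of $H$ formed by the edges $uv$ for which $(x,uv)$ labels a path of the group. It has at most $s$ edges, and each of its vertices $u$ satisfies $\phi(x,u)\in T$.

The subgraph $H_x$ is proper. Indeed, two edges of color $i$ at $u$ would give two paths ending at the same terminal $\tau(\phi(x,u),i)$.

For each nonempty $H_x$, delete one vertex of maximum weight, and call the result $P_x$. Since $H$ is simple, this removes at most $d_T(x)-1$ edges. By sparsity, the group loses at most $\Delta|T|$ edges in total.

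Next we bound the weights. For an integer $j\ge1$, let $T_j$ be the set of sites in $T$ whose class has weight at least $j$. The graph $H_x$ has at most $d_{T_j}(x)$ vertices of weight at least $j$. If it has any, then the deleted vertex is one of them. Applying sparsity to each $T_j$ gives
$$\sum_xw(P_x)\le\sum_{j\ge1}\sum_x(d_{T_j}(x)-1)_+\le\Delta\sum_{j\ge1}|T_j|.$$
The last sum is the total weight of the sites in $T$.

Now sum over all groups. Their sets of end sites are disjoint. There are $rk$ sites in all, of total weight $rW$. Thus the subgraphs $P_x$, over all groups and copies, have total weight at most $\Delta rW$. Their total number of edges is at least
$$R/2-\Delta rk\ge R/4.$$
So one of them has at least one edge and satisfies $e(P_x)/w(P_x)\ge R/(4\Delta rW)$. We remove its isolated vertices and output it. ∎

**Remark 4.3.** The soundness proof does not depend on the dimensions of the grid. We may therefore pad the grid to a square, which at most squares $N$. All our results hold for square grids and their walls, with the exponents in Theorems 1.1 and 1.3 halved and with $n^{36}$ in place of $n^{18}$ in Theorem 1.2.

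## 5 Hardness of Disjoint Paths

### 5.1 Reduction from 2-CSP

Fix $\varepsilon\in(0,1)$ and a satisfiable instance of size $n$.

We first arrange that each pair of variables carries at most one constraint. Sort the pairs into at most $1+\log n$ buckets according to their number of constraints, so that these numbers differ by at most a factor of two within a bucket. Keep the bucket with the most constraints. Replace the constraints on each of its pairs by their intersection. The new instance is satisfiable, and passing back to the original instance loses a factor of at most $2(1+\log n)$ in the fraction satisfied.

We use the following parameters, which stay fixed throughout the recursion:
$$\eta=\frac{\varepsilon^2}{60},\qquad g=n^\eta,\qquad\lambda=n^{\varepsilon/8},\qquad\beta=\frac1{8g^2},$$
$$a=\Big\lceil\frac{\lambda g}{\beta}\Big\rceil,\qquad b=\frac{4a}{\beta},\qquad\theta=\frac{\beta}{2b^2}.$$

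A *sub-instance* is a nonempty set of constraints together with the variables that occur in them. Every sub-instance is satisfiable. Within a sub-instance, let $\mathrm{vol}(S)$ be the sum of the degrees of the variables in $S$, and let $\mathrm{in}(S)$ be the number of constraints with both variables in $S$.

The next lemma uses a router either to label part of the instance well or to find a much smaller part on which to recurse.

**Lemma 5.1.** *There is $\gamma=\Omega(\varepsilon^4)$ for which the following holds. Given a $9N^\gamma$-router and a sub-instance with $m$ constraints, one can find in polynomial time a nonempty set $S$ of its variables, together with one of two outcomes:*

- *(A) an assignment to $S$ that satisfies at least $\theta\,\mathrm{vol}(S)$ constraints inside $S$;*
- *(B) the guarantee that $\frac\beta4\mathrm{vol}(S)\le\mathrm{in}(S)<m/\lambda$.*

*Proof.* Let $k$ be the number of variables in the sub-instance.

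Suppose first that $m<4g^2k$. A spanning forest of the constraint graph has at least $k/2>\beta m$ edges. Its constraints are simultaneously satisfiable, and dynamic programming finds an assignment that satisfies them. Take $S$ to be the set of all variables. Since $\mathrm{vol}(S)=2m$ and $\theta\le\beta/2$, we have outcome (A). From now on assume that $m\ge4g^2k$.

**The routing instance.** Let $H$ have a vertex $(v,y)$ for each variable $v$ and label $y$, and put this vertex in class $v$. Give each constraint its own color, and add an edge of that color for each pair of labels it allows. A satisfying assignment gives a rainbow transversal with $m$ edges.

Apply Lemma 3.2 with $D=\lceil3/\eta\rceil$. For large $n$ we have $s(m)\le gm$ and $2s(m)\le n^2$. Since $n^{2/D}+1\le g$, the overlay is $(2s(m),g)$-sparse.

Theorem 4.1 now gives a grid with $N\le n^{C/\eta}$ vertices, where $C$ is an absolute constant. Set $\gamma=\eta^2/(2C)$. Then $9N^\gamma\le g$. By completeness, the router returns
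$$R\ge rm/g\ge4grk$$
paths.

Apply soundness with $\Delta=g$, weighting each variable by its degree, so that $W=2m$. We obtain a proper subgraph $P$ with
$$0<\beta\,w(P)\le e(P)\le gm.\tag{1}$$

**Decoding.** Let $\ell(v)$ be the number of vertices of $P$ in class $v$, and let $S_t=\{v:\ell(v)\ge t\}$ for integers $t\ge1$. Then
$$\sum_{t\ge1}\mathrm{vol}(S_t)=w(P)\qquad\text{and}\qquad\mathrm{vol}(S_t)\le w(P)/t.$$
By (1), every $t>a$ satisfies $\mathrm{in}(S_t)\le\mathrm{vol}(S_t)<m/\lambda$. If some nonempty $S_t$ with $t>a$ has $\mathrm{in}(S_t)\ge\frac\beta4\mathrm{vol}(S_t)$, we return it with outcome (B). Otherwise,
$$\sum_{t>a}\mathrm{in}(S_t)\le\frac\beta4w(P).\tag{2}$$

Since $P$ is proper, its edges of any one color form a matching. The number of edges of $P$ belonging to the constraint on $u$ and $v$ is therefore at most
$$\min\{\ell(u),\ell(v)\}\le a+|\{t>a:u,v\in S_t\}|.\tag{3}$$
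Call $v$ *heavy* if $\ell(v)>b$. At most $w(P)/b$ constraints involve a heavy variable. Summing (3) over these constraints and using (2), we see that they account for at most
$$\frac{a\,w(P)}b+\frac\beta4w(P)=\frac\beta2w(P)$$
edges of $P$.

Let $S=\{v:1\le\ell(v)\le b\}$. By (1), at least $\frac\beta2w(P)$ edges of $P$ have both classes in $S$. In particular, $S$ is nonempty.

Give each $v\in S$ an independent uniformly random label among its $\ell(v)$ labels in $P$. Each of these edges is selected with probability at least $b^{-2}$, and selected edges correspond to distinct satisfied constraints. The expected number of satisfied constraints is thus at least $\theta w(P)\ge\theta\,\mathrm{vol}(S)$. The method of conditional expectations gives outcome (A). ∎

*Proof of Theorem 1.1.* Proposition 2.1 supplies the router required by Lemma 5.1. We solve a sub-instance by repeating the following steps until no constraint remains.

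1. Apply Lemma 5.1 to the remaining constraints, obtaining a set $S$.
2. In outcome (A), use the given assignment to $S$. In outcome (B), recursively solve the sub-instance of constraints inside $S$, and label any other variables of $S$ arbitrarily.
3. Fix these labels and delete every constraint that involves a variable of $S$.

Variables that are never labeled receive arbitrary labels at the end.

We claim that on a sub-instance with at most $\lambda^j$ constraints, this procedure satisfies at least a $\theta(\beta/4)^j$ fraction of them. An iteration deletes at most $\mathrm{vol}(S)$ constraints, where volume is measured in the current sub-instance. So it suffices to show that the iteration satisfies at least $\theta(\beta/4)^j\mathrm{vol}(S)$ of those constraints.

This is immediate in outcome (A). In outcome (B) we have $1\le\mathrm{in}(S)<\lambda^{j-1}$, which is impossible for $j=0$. For $j\ge1$, induction shows that the recursive call satisfies at least
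$$\theta(\beta/4)^{j-1}\mathrm{in}(S)\ge\theta(\beta/4)^j\mathrm{vol}(S)$$
constraints. This proves the claim.

Let $J=\lceil8/\varepsilon\rceil$, so that $n\le\lambda^J$. The recursion has depth at most $J+1$, and each call makes at most $n$ iterations. The running time is therefore polynomial for fixed $\varepsilon$.

Finally, $a\le16\lambda g^3$ and $b\le512\lambda g^5$, so $\theta\ge2^{-22}\lambda^{-2}g^{-12}$. Since $12+2J\le30/\varepsilon$, the fraction of constraints satisfied is at least
$$\theta(\beta/4)^J=\Omega_\varepsilon\big(\lambda^{-2}g^{-12-2J}\big)=\Omega_\varepsilon\big(n^{-3\varepsilon/4}\big).$$
After the initial loss of $2(1+\log n)$, this is still at least $n^{-\varepsilon}$ for large $n$. ∎

*Proof of Theorem 1.3(1).* Take $\varepsilon<1$ from Conjecture 2.2 and $\gamma$ from Theorem 1.1. Given an $N^\gamma$-approximation, run the resulting 2-CSP algorithm up to its polynomial time bound. Accept exactly when it returns an assignment that satisfies at least an $n^{-\varepsilon}$ fraction of the constraints. This decides the NP-hard gap problem in polynomial time. ∎

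### 5.2 Reduction from Densest $k$-Subgraph

Here the classes and colors are chosen at random. The following lemma extracts one small dense subgraph from a routing. If the routing algorithm is randomized, we first amplify its success probability by repetition, and its failure probability is then negligible.

**Lemma 5.2.** *Suppose that some routing problem has a polynomial-time $\alpha$-approximation, with $\alpha$ nondecreasing. We are given an $n$-vertex graph and positive integers $k,h$ such that some $k$ vertices span at least $h$ edges. Put $s=s(100h)$ and $\sigma=\lceil n/k+3\log n\rceil$. In polynomial time, with probability at least $0.9$, we can find a subgraph $P$ without isolated vertices such that*
$$1\le e(P)\le s\qquad\text{and}\qquad\frac{e(P)}{|V(P)|}\ge\frac h{\rho k}.$$
*Here $\rho=O(\alpha(N)\log n)$ and $N=O(\sigma^6s^3kh^2)$.*

*Proof.* Independently assign each vertex a uniformly random class in $[100k]$ and each edge a uniformly random color in $[100h]$. Delete the edges that lie inside a class.

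Fix a set $U$ of $k$ vertices and a set $F$ of $h$ edges that it spans. Call an edge of $F$ *lost* if one of its endpoints shares a class with another vertex of $U$, or if it shares a color with another edge of $F$. Each edge is lost with probability at most $0.03$. By Markov's inequality, with probability at least $0.94$ at least $h/2$ edges are not lost. These edges form a rainbow transversal.

By a Chernoff bound, a fixed class has more than $\sigma$ vertices with probability at most $2^{-\sigma}\le n^{-3}$. So all classes have size at most $\sigma$ with probability $1-o(1)$.

Apply Lemma 3.3 with $t=2s$. With probability at least $39/40$, we get a $(2s,\Delta)$-sparse overlay with $r=88\sigma^2s$ and $\Delta=O(\log n)$. All these events hold together with probability at least $0.9$.

The grid of Theorem 4.1 has $N=O(r^3kh^2)=O(\sigma^6s^3kh^2)$ vertices. Write $\alpha=\alpha(N)$. By completeness and Proposition 2.1, we find $R\ge rh/(18\alpha)$ paths.

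If $R\ge400\Delta rk$, apply soundness with unit weights on the $100k$ classes. It gives a subgraph $P$ with
$$\frac{e(P)}{|V(P)|}\ge\frac R{400\Delta rk}\ge\frac h{7200\alpha\Delta k}.$$
If $R<400\Delta rk$, then $h/(7200\alpha\Delta k)<1$, and we output a single edge. In both cases $\rho=14400\alpha\Delta$ suffices. ∎

*Proof of Theorem 1.2.* We try every possible value $h^*\ge1$ of the optimum and keep the best result. Consider the correct value, and put $h=\lceil h^*/2\rceil$.

In Lemma 5.2 we have $\sigma=O(n)$ and $s=O(n^2\log^4n)$, so $N\le n^{18}$ for large $n$. We may thus take $\rho=O(\alpha(n^{18})\log n)$. Repeating each application of the lemma $O(\log n)$ times makes all applications succeed with high probability.

Start with $U=\emptyset$. While $|U|<k$ and $U$ spans fewer than $h$ edges, apply Lemma 5.2 to the graph with the edges inside $U$ removed, and add $V(P)$ to $U$. The lemma applies because the optimal solution still has at least $h^*-(h-1)\ge h$ edges. Each iteration enlarges $U$.

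The subgraphs found are edge-disjoint, so $U$ always spans at least $h|U|/(\rho k)$ edges. If the process ends with $|U|<k$, then $U$ spans at least $h$ edges, and we pad it to $k$ vertices. Otherwise,
$$k\le|U|\le k+\frac{s\rho k}{h}=O(\rho k\log^4n).$$
A uniformly random $k$-subset of $U$ then spans, in expectation, at least
$$\frac{h|U|}{\rho k}\cdot\frac{k(k-1)}{|U|^2}=\Omega\Big(\frac h{\rho^2\log^4n}\Big)$$
edges. Conditional expectations find such a subset. ∎

*Proof of Theorem 1.3(2).* Suppose that some routing problem has a randomized polynomial-time $N^{1/41-\varepsilon}$-approximation, where $0<\varepsilon<1/41$. Choose $\delta\le\varepsilon$ small enough for Conjecture 2.3. Set $k=\lfloor n^{1/3}\rfloor$ and $h=\lceil k^{3/2-\delta}/2\rceil$.

In Lemma 5.2 we have $\sigma=O(n^{2/3})$ and, for large $n$, $h\le2s\le\sqrt n$. Hence
$$N=O\big(n^4\cdot n^{3/2}\cdot n^{1/3}\cdot n\big)=O(n^{41/6}).$$
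Run the algorithm of the lemma $O(\log n)$ times. Accept if some run returns a subgraph $P$ with at most $\sqrt n$ vertices and at least $2\lceil\log n\rceil\,|V(P)|$ edges.

**Completeness.** Suppose that some $k$ vertices have average degree at least $k^{1/2-\delta}$. Then they span at least $h$ edges. With high probability, some run returns a subgraph with at most $2s\le\sqrt n$ vertices and
$$\frac{e(P)}{|V(P)|}=\Omega\Big(\frac{n^{1/6-\delta/3}}{n^{1/6-41\varepsilon/6}\log n}\Big)\ge n^{6\varepsilon}.$$
So we accept.

**Soundness.** In $G(n,n^{-1/2})$, fix a set of $t\le\sqrt n$ vertices and let $z=2t\lceil\log n\rceil$. The probability that this set spans at least $z$ edges is at most
$$\Big(\frac{et^2n^{-1/2}}{2z}\Big)^z\le2^{-z}\le n^{-2t}.$$
A union bound over the at most $n^t$ sets of each size $t$ shows that, with probability $1-o(1)$, no subgraph meets the acceptance condition. So we reject.

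This algorithm contradicts Conjecture 2.3. ∎

## 6 Conclusion and Discussions

An $N^\gamma$-approximation for disjoint paths in grids or walls, for every $\gamma>0$, would give $n^\varepsilon$-approximations, for every $\varepsilon>0$, for both satisfiable Label Cover and Densest $k$-Subgraph. Polynomial hardness for either of these problems therefore carries over to undirected routing.

The main remaining question is whether the conjectures can be removed from Theorem 1.3. A related question is whether our reductions have a converse: would a sufficiently good approximation for 2-CSP give an $N^\varepsilon$-approximation for NDP in grids?

It would also be interesting to determine the right exponent. Our bound of $1/41$ is far from the exponent $1/4$ of the algorithm in [CK15]. Much of the loss comes from the number of copies in the overlay and from the area used to shift the tracks.

## A Known Connections between Routing Problems (Proof of Proposition 2.1)

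A wall is a subgraph of its grid. So an $\alpha$-approximation for NDP in either graph is already an $\alpha$-router.

Now consider an $\alpha$-approximation for EDP in walls. Node-disjoint paths are edge-disjoint, so it returns $R\ge\mathrm{OPT}/\alpha(N)$ paths. A wall has maximum degree three. Hence each vertex lies on at most three of these paths, and a vertex shared by two paths is an endpoint of at least one of them.

The two endpoints of a path meet at most four other paths. The graph that records which paths intersect therefore has at most $4R$ edges. The minimum-degree greedy algorithm finds an independent set of size at least $R/9$ in this graph, and the corresponding paths are node-disjoint. ∎
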